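\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Val}{Val}

\title[Sharp fractal Strichartz estimates]{Sharp fractal Strichartz estimates\\ for the wave equation in high dimensions}
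\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to the endpoint and for every $q\ge2$, the regularity needed in the $L^q(d\mu)$ Strichartz estimate for the wave equation in $\R^{n+1}$ when $\mu$ is $\alpha$-dimensional and $n+1-\alpha\le cn$. Here $c$ is a small absolute constant. The sharp exponent is not the conjectured one. As $q$ varies, it is attained by lattice examples of about $n$ different dimensions.
\end{abstract}
\maketitle

\section{Introduction}

Let $u$ solve the Cauchy problem
\[
\partial_t^2u-\Delta u=0,\qquad u(\cdot,0)=u_0,\quad \partial_tu(\cdot,0)=u_1
\]
in $\R^n\times\R$. Strichartz \cite{St} bounded $\|u\|_{L^q(\R^{n+1})}$ by $\|u_0\|_{\dot H^s}+\|u_1\|_{\dot H^{s-1}}$ for $\frac{2(n+1)}{n-1}\le q<\infty$ and $s=\frac n2-\frac{n+1}q$. Questions about unions of circles and spheres \cite{Wo,Ob} lead to the analogous inequality for a fractal measure,
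\begin{equation}\label{fs}
\|u\|_{L^q(d\mu)}\lesssim\langle\mu\rangle_\alpha^{1/q}\big(\|u_0\|_{H^s}+\|u_1\|_{H^{s-1}}\big).
\end{equation}

\begin{defn}
A Borel measure $\mu$ on the unit ball of $\R^{n+1}$ is \emph{$\alpha$-dimensional} if $\langle\mu\rangle_\alpha=\sup_{z,r}r^{-\alpha}\mu(B(z,r))$ is finite. We write $s_n(\alpha,q)$ for the infimum of the $s$ such that \eqref{fs} holds for all these measures.
\end{defn}

The case $n=2$ was treated by Wolff \cite{Wo} and Erdo\u gan \cite{Er}. Cho, Ham and Lee \cite{CHL} settled the case $n=3$, and the range $\alpha>n$ in all dimensions. For $1\le\alpha\le n$ and $q\ge2$ they conjectured that
\begin{equation}\label{conj}
s_n(\alpha,q)=\max\Big\{\frac n2-\frac\alpha q,\ \frac{n+1}4+\frac{1-\alpha}{2q}\Big\}.
\end{equation}
Later work has mostly concerned $q=2$. Harris \cite{Ha1,Ha2} improved the upper bounds and showed that \eqref{conj} can fail when $n\ge6$. Du, Harris and Li \cite{DHL} improved both the upper and the lower bounds, and proved \eqref{conj} for $n=4$, $q=2$, $\alpha\ge19/5$. Weighted cone estimates under related dimension conditions, with examples of lattice and Knapp type, appear in work of Wang \cite{Wa}.

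We find $s_n(\alpha,q)$ for all $q\ge2$ in an interval of $\alpha$ whose length is proportional to $n$. Put
\[
m=n+1-\alpha,\qquad \vt=1-\frac2q,\qquad \nu_k=\frac{m+(k-\alpha)_+}k,
\]
and, for integers $3\le k\le\lceil\alpha\rceil$,
\[
\kappa_1=1-\frac{m-1}2-\vt\,\frac{\alpha+1}2,\qquad
\kappa_k=1-\nu_k-\vt\,\frac{\alpha+\min\{k,\alpha\}}2 .
\]
Let $\kappa=\max\{0,\kappa_1,\kappa_3,\kappa_4,\dots,\kappa_{\lceil\alpha\rceil}\}$.

\begin{theorem}\label{wave}
There is an absolute constant $c>0$ such that, if $1\le n+1-\alpha\le cn$ and $2\le q\le\infty$, then
\[
s_n(\alpha,q)=\frac n2-\frac\alpha q+\frac\kappa2 .
\]
\end{theorem}

The terms $0$ and $\kappa_1$ give the two exponents in \eqref{conj}. When $m\ge2$ the term $\kappa_1$ plays no role, and every integer $k$ between roughly $m+\sqrt{m(n+1)}$ and $\alpha$ gives the maximum on an interval of $q$. In particular we obtain the fractal counterpart of the Strichartz exponent $\frac{2(n+1)}{n-1}$.

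\begin{corollary}
Let $2\le m\le cn$ and $q\ge 2$. Then $s_n(\alpha,q)$ equals the scaling exponent $\frac n2-\frac\alpha q$ if and only if
\[
1-\frac2q\ \ge\max_{k\in\Z,\ 3\le k\le\alpha}\frac{2(k-m)}{k(\alpha+k)} .
\]
\end{corollary}

Over real $k$ this maximum is $2(\sqrt{n+1}+\sqrt m)^{-2}$. For comparison, the Strichartz exponent corresponds to $2/(n+1)$, while \eqref{conj} predicts $0$ as soon as $m\ge3$.

\begin{rmk}
The constant $c$ given by the proof is very small, so Theorem \ref{wave} concerns large $n$ only. We expect the same formula for all $n\ge3$ and $1\le\alpha\le n$, but we do not prove this. The restriction on $m$ is used only in Section \ref{sec:opt}.
\end{rmk}

We use null coordinates $z=(x,y,t)\in\R\times\R^{n-1}\times\R$, in which the extension operator for a sector of the light cone is
\[
Ef(z)=\int_1^2\int_{[0,1)^{n-1}}e^{2\pi i\lambda(x-v\cdot y+|v|^2t/2)}f(\lambda,v)\,dv\,d\lambda .
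\]
The upper bound in Theorem \ref{wave} comes from the following estimate.

\begin{theorem}\label{cone}
Let $\alpha,q$ be as in Theorem \ref{wave}. Let $\mu$ be a measure on $[0,R)^{n+1}$ with $\mu(B(z,r))\le r^\alpha$ for all $z$ and $r\ge1$. Then, for every $\eps>0$,
\[
\|Ef\|_{L^q(d\mu)}\le C_\eps R^{\kappa/2+\eps}\|f\|_2 .
\]
\end{theorem}

The lower bound does not need large $n$.

\begin{proposition}\label{nec}
Let $n\ge3$, $1\le\alpha\le n$ and $q\ge2$. If $3\le k\le\lceil\alpha\rceil$ and $\nu_k\le\frac12$, then $s_n(\alpha,q)\ge\frac n2-\frac\alpha q+\frac{\kappa_k}2$.
\end{proposition}

The examples are those of Barcel\'o, Bennett, Carbery, Ruiz and Vilela \cite{BBCRV}, placed near a subspace of intermediate dimension as in \cite{DKWZ,Du}. For $q=2$ the resulting bound is in \cite{DHL}. Our contribution is the matching upper bound.

The proof of Theorem \ref{cone} uses neither decoupling nor multilinear restriction. We expand wave packets through about $\log R$ scales of bounded ratio, and bound the operator norm by entropies of a random point on a random light ray. The main geometric fact is a saturation property. Suppose that the rays through a point spread in a subspace $W$ at angle $\phi$, and that the points on a ray spread over time $\tau$. Then the points are equidistributed along $W$ at scale $\phi\tau$, and across the wave front at scale $\phi^2\tau$. This turns Theorem \ref{cone} into a problem about sumsets of scales. A theorem of Ruzsa \cite{Ru} shows that near extremizers of that problem look like the lattice examples, and these can be analysed exactly.

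The closest method known to us is that of Zhao and Zhao \cite{ZZ}. They treat the paraboloid in $\R^3$ by comparing the branching of directions and of times along paths of wave packets, using the Furstenberg set theorem and an addition theorem for sets of scales. Our saturation lemma is in the spirit of Bourgain \cite{Bo}, Hochman \cite{Ho}, Orponen \cite{Or} and Wu \cite{Wu}, but is proved directly. Lemma \ref{chain} adapts Hirschman's proof of the entropic uncertainty principle \cite{Hi}, and condition \eqref{adm} is a form of Guth's transverse equidistribution \cite{Gu}.

\subsubsection*{Average decay estimate}
The best decay exponent for the mean square of $\widehat\mu(R\,\cdot)$ over the truncated cone is $n-2s_n(\alpha,2)$; see \cite{DHL}. In the range of Theorem \ref{wave} it is therefore $\alpha-\kappa$, with $\vt=0$.

\subsubsection*{Organization of the paper}
Section \ref{sec:ent} reduces Theorem \ref{cone} to an entropy inequality. Section \ref{sec:sat} proves the saturation lemma, and Section \ref{sec:count} adds up its gains over all scales. Theorems \ref{cone} and \ref{wave} are proved in Section \ref{sec:opt}, and Proposition \ref{nec} in Section \ref{sec:nec}.

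\section{Reduction to entropy}\label{sec:ent}

Write $d=n+1$ and let $2\le q<\infty$. Fix a small $\eps>0$ and then an integer $L$, large in terms of $\eps$ and $n$. We may assume $R=L^{2J}$ with $J$ large. Until Section \ref{sec:opt}, implicit constants depend only on $n$. Entropy $H$, mutual information $I$ and $\log$ are taken to base $L$, so the logarithm of such a constant is at most $\eps$. We put $[y]_b=\lfloor L^{-b}y\rfloor$, coordinatewise, and $[y]=[y]_0$. The orthogonal projections onto a subspace $W$ and its complement are $\Pi_W$ and $\Pi_W^\perp$. From now on the letter $u$ denotes an angular scale.

\subsubsection*{Planks and cells}
For $v\in\R^{n-1}$ let
\[
G_vz=(x_v,y_v,t)=(x-v\cdot y+|v|^2t/2,\ y-tv,\ t),
\]
so that $G_vG_{v'}=G_{v+v'}$. A \emph{cap} of level $j$ is an $L$-adic cube $\tau\subset[0,1)^{n-1}$ of side $L^{-j}$. Let $v_\tau$ be its lowest corner and $A_\tau=\operatorname{diag}(L^{-1},L^{-j},L^{-2j})G_{v_\tau}$. A \emph{plank} of level $j$ is a pair $B=(\tau,z_B)$ with $A_\tau z_B\in\Z^d$. We think of it as the set $z_B+A_\tau^{-1}[0,1)^d$. A plank of level $0$ is identified with its corner $z$, and $w(z)$ is its $\mu$-measure.

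Let $\tau'$ have level $j-1$ and let $A_{\tau'}z_C\in\Z\times L\Z^{n-1}\times\Z$. The planks
\[
B'=(\tau',z_C+A_{\tau'}^{-1}(0,\bi,0)),\qquad \bi\in\{0,\dots,L-1\}^{n-1},
\]
form a \emph{cell} $C$ of level $j$. For the subcap $\tau$ with $v_\tau=v_{\tau'}+L^{-j}\bj$, let $B=B(C,\bj)$ be the plank with cap $\tau$ that contains $z_C$. We have
\[
A_\tau A_{\tau'}^{-1}(x,y,t)=\Big(x-\frac{\bj\cdot y}{L^2}+\frac{|\bj|^2t}{2L^3},\ \frac yL-\frac{t\bj}{L^2},\ \frac t{L^2}\Big).
\]
Hence $C$ is determined by $B$ and the time coordinate of $z_C$, and
\begin{equation}\label{step}
A_\tau(z_{B'}-z_B)=\varrho+(-\bi\cdot\bj/L^2,\ \bi/L,\ 0),\qquad\varrho=\varrho(C,\bj)\in[0,1)^d .
\end{equation}
A \emph{path} is a sequence $z=B_0,C_1,B_1,\dots,C_J,B_J$ in which $B_{j-1}$ is the member $\bi_j$ of $C_j$ and $B_j=B(C_j,\bj_j)$. We write $\theta_j$ for the cap of $B_j$, $v_j$ for its corner, and $v=v_J$. The path up to $C_{j+1}$ is determined by $(z,\theta_j)$.

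Let $\mathcal H=L^2[0,1)$. A family of operators $U_C(\bi,\bj)$ on $\mathcal H$ is \emph{admissible} if, for every cell $C$, every subspace $W\subset\R^{n-1}$ and all $\mathbf a,\mathbf b$,
\begin{equation}\label{adm}
\big\|\big(U_C(\bi,\bj)\big)_{[\Pi_W^\perp\bi]=\mathbf a,\ [\Pi_W^\perp\bj]=\mathbf b}\big\|_{\ell^2(\mathcal H)\to\ell^2(\mathcal H)}\le L^{-\frac12\codim W}.
\end{equation}
It defines operators $U_j\psi(B')=\sum_\bj U_C(\bi,\bj)\psi(B(C,\bj))$ from level $j$ to level $j-1$. Put
\[
\mathcal A=\|w^{1/q}U_1\cdots U_J\|_{\ell^2(\mathcal H)\to\ell^q(\mathcal H)} .
\]

\begin{lemma}\label{factor}
We have $\|Ef\|_{L^q(d\mu)}\le C_LC^J(\sup\mathcal A)\|f\|_2$, the supremum being over admissible families.
\end{lemma}

\begin{proof}
After a dilation we may replace $2\pi$ in the phase by a small constant $c_0$. Multiply $Ef$ by $\psi_0(t/R)$, where $\psi_0$ is a Schwartz function with $|\psi_0|\ge1$ on $[0,1]$ and spectrum in $[-c_0,c_0]$. Call the result $F$, and let $F_\tau$ be the part coming from $v\in\tau$. The spectrum of $F_\tau\circ A_\tau^{-1}$ lies in $[c_0L,2c_0L]\times[-1,1]^n$. For $\zeta\in\R^d$ define $\psi_\zeta(B)\in\mathcal H$ by $\psi_\zeta(B)(x)=F_\tau(z_B+\zeta+(Lx,0,0))$. Since the spectra are bounded, and by Plancherel's theorem at each time,
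\[
\|F\|_{L^q(d\mu)}\le C_L\sup_\zeta\|w^{1/q}\psi_\zeta\|_{\ell^q(\mathcal H)},\qquad
\sum_{B\text{ with cap }\theta}\|\psi_\zeta(B)\|^2\lesssim L^{-(n-1)J}\|f1_\theta\|_2^2 .
\]
The first norm on the right is taken at level $0$. The second inequality holds for each cap $\theta$ of level $J$, uniformly in $\zeta$.

Let $\varphi$ be a Schwartz function on $\R^n$ with $\widehat\varphi=1$ on $[-1,1]^n$ and $\widehat\varphi=0$ off $[-2,2]^n$. Let $\chi\in C_c^\infty(0,\infty)$ equal $1$ on $[c_0,2c_0]$. The sampling formula in $(y,t)$ and \eqref{step} give
\[
\psi_\zeta(B')=\sum_{\bk=(k_0,\bk')\in\Z\times\Z^n}\ \sum_\bj U_{C,\bk}(\bi,\bj)\,\psi_{\zeta+A_\tau^{-1}\bk}(B(C,\bj)),
\]
where, with $\varrho=(\varrho_0,\varrho')$,
\[
U_{C,\bk}(\bi,\bj)\psi(x)=\varphi\big(\varrho'+(\bi/L,0)-\bk'\big)\,\big(\chi(D_x/L)\psi\big)(x+\varrho_0-k_0-\bi\cdot\bj/L^2).
\]
When this is iterated, the final shift depends only on $\zeta$, the vectors $\bk$ and the final cap. So it suffices to show that each block of $U_{C,\bk}$ as in \eqref{adm} has norm $\lesssim(1+|\bk|)^{-d-1}L^{\frac12\dim W}$.

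For large $|k_0|$ the entries are $O((L|\bk|)^{-10d})$, which is enough. For bounded $k_0$, expand the factor $\varphi$ in a Fourier series in $\bi/L$. The coefficients decay rapidly in $\bk'$ and in the frequency, uniformly in $\bj$. By Plancherel's theorem in $x$ we are left with the scalar matrix $e^{-i\xi\,\bi\cdot\bj/L}$, $\xi\sim1$. After removing unimodular row and column factors we may assume $|\Pi_W^\perp\bi|,|\Pi_W^\perp\bj|\lesssim1$, and a Taylor expansion removes these components from the phase. The points $\Pi_W\bi$ and $\Pi_W\bj$ lie in a ball of radius $O(L)$ in $W$, with $O(1)$ of them in each unit ball. The large sieve inequality in $W$ gives the bound $O(L^{\frac12\dim W})$.
\end{proof}

\begin{lemma}\label{chain}
If $\mathcal A>0$, there is a Markov chain on paths such that, for every assignment of subspaces $W=W(C)$ to cells,
\begin{align*}
2\log\mathcal A\le{}&(1-\vt)\E\log w(z)-\vt H(z)+\sum_{j=1}^JH(C_j\mid B_j)\\
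&+\sum_{j=1}^J\Big(H([\Pi_W^\perp\bi_j]\mid C_j)+H([\Pi_W^\perp\bj_j]\mid C_j)-\E\codim W(C_j)\Big).
\end{align*}
\end{lemma}

\begin{proof}
Only finitely many paths have $w(z)>0$. Choose unit vectors $\psi\in\ell^2(\mathcal H)$ and $g\in\ell^{q'}(\mathcal H)$ that attain $\mathcal A$. Call the pairs $(B_{j-1},C_j)$ and $(C_j,B_j)$ edges. For a function $\omega$ on edges put
\[
\mathcal B(\omega)=\sum_{\text{paths}}w(z)^{1/q}\big\langle U_{C_1}(\bi_1,\bj_1)\cdots U_{C_J}(\bi_J,\bj_J)\psi(B_J),g(z)\big\rangle\prod_{e\in\text{path}}\omega(e).
\]
Let $\omega_0$ maximize $|\mathcal B|$ subject to $|\omega|\le1$, with $\mathcal B(\omega_0)=\mathcal A_0\ge\mathcal A$. Let $\mathcal A_0P(e)$ be the part of $\mathcal B(\omega_0)$ coming from paths through $e$. Varying $\omega_0(e)$ alone gives $|1-P(e)|+|P(e)|\le1$, so $P(e)\in[0,1]$. At every vertex the sums of $P$ over the edges on its two sides agree. Thus there is a Markov chain in which each edge $e$ has probability $P(e)$.

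Define weights on edges by
\begin{align*}
\lambda(B_{j-1},C_j)^2&=L^{\codim W}P([\Pi_W^\perp\bi_j]\mid C_j),\\
\lambda(C_j,B_j)^2&=P(C_j\mid B_j)\,P([\Pi_W^\perp\bj_j]\mid C_j),
\end{align*}
and multiply $\lambda(z,C_1)$ by $w(z)^{-1/q}\|g(z)\|^{q'/2-1}$. Edges of probability zero receive a positive weight, which we let tend to $0$. The squared norm of a block matrix is at most the sum of the squared norms of its blocks. By \eqref{adm} and $\sum_CP(C\mid B)=1$, each weighted $U_j$ is therefore a contraction on $\ell^2(\mathcal H)$. Hence $|\mathcal B(\lambda\omega)|\le1+o(1)$ whenever $|\omega|\le1$.

The function $\Phi(\zeta)=\mathcal B(\lambda^\zeta\omega_0)/\mathcal A_0$ has $\Phi(0)=1$. It is bounded by $1$ on $\operatorname{Re}\zeta=0$ and by $(1+o(1))/\mathcal A_0$ on $\operatorname{Re}\zeta=1$. The three lines theorem, differentiated at $0$, gives $\log\mathcal A_0\le-\sum_eP(e)\log\lambda(e)$. This is the assertion, because $(2-q')\E\log\|g(z)\|=\vt\,\E\log\|g(z)\|^{q'}\le-\vt H(z)$.
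\end{proof}

\subsubsection*{A random ray}
We sample the chain in two stages. First choose $B_J$. For each cell $C$ with $P(C\mid B_J)>0$, choose independently one plank of $C$ with law $P(\,\cdot\mid C)$, and repeat inside each chosen plank. This gives a random tree $\ell$, which we call a \emph{ray}. Then descend the tree, choosing cells with the probabilities $P(C_j\mid B_j)$. The resulting path has the law of the chain. It is determined by $\ell$ and the time $t$ of $z$, and $H(t\mid\ell)=\sum_jH(C_j\mid B_j)$.

For any time $t\in[0,R)$ let $\ell(t)=(\ell^x(t),\ell^y(t))=(x_v,y_v)(z_B)$, where $B$ is the smallest plank of the tree whose time interval contains $t$. The sampled point satisfies $(x_v,y_v)(z)=\ell(t)$. By \eqref{step},
\begin{equation}\label{rough}
|\ell^x(t)-\ell^x(t')|\lesssim JL,\qquad|\ell^y(t)-\ell^y(t')|\lesssim L^{\lceil T/2\rceil}\qquad\text{if }[t]_T=[t']_T .
\end{equation}

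\section{Saturation}\label{sec:sat}

\subsubsection*{Regularization}
For $0\le u<J$ and $0<T\le2J$ consider the bounded random variables
\[
\Sigma_u=L^{2u}\operatorname{Cov}(v\mid z,\theta_u),\qquad\Sigma_T'=L^{-2T}\operatorname{Var}(t\mid\ell,[t]_T).
\]
We use parameters
\[
L\ll\beta^{-1}\ll K\ll M\ll D\ll\beta_1^{-1}\ll J,
\]
each sufficiently large in terms of the earlier ones. Iterating the map $\beta\mapsto\beta_1$ about $\eps^{-6}$ times, we can choose them so that the expected total number of eigenvalues of all $\Sigma_u$, $\Sigma_T'$ in $(\beta_1,\beta]$ is $O(\eps^6J)$. They stay bounded as $J\to\infty$. Call an index \emph{clean} if it has no such eigenvalue.

Let $W_u$ be spanned by the eigenvectors of $\Sigma_u$ with eigenvalue above $\beta$, and define $W_T'\in\{0,\R\}$ in the same way. By the Markov property $W_u$ is a function of $C_{u+1}$. We use it in Lemma \ref{chain}. Given $C_{u+1}$, the vector $\Pi_{W_u}^\perp\bj_{u+1}$ has bounded variance, so its integer part has entropy $O(\eps)$. Therefore $2\log\mathcal A\le\mathcal F+O(\eps J)$, where
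\begin{gather}
\mathcal F=(1-\vt)\E\log w(z)-\vt H(z)+H(t\mid\ell)-\sum_{u<J}e_u,\label{F}\\
e_u=\E\codim W_u-H([\Pi_{W_u}^\perp\bi_{u+1}]\mid C_{u+1})\ge-O(\eps).\notag
\end{gather}

The spaces $W_u$ vary slowly. Fix $1\le l\le2D$. The law of total variance gives $\E(\Sigma_{u+l}\mid z,\theta_u)\le L^{2l}\Sigma_u$. So if $u$ is clean, then $\operatorname{tr}\Pi_{W_u}^\perp\Sigma_{u+l}\le\beta_1^{1/2}$ except with probability $\eps^6$. In that case $W_{u+l}$ is almost contained in $W_u$, and $\dim W_{u+l}\le\dim W_u$. Since $\sum_u(\dim W_u-\dim W_{u+l})=O(D)$, the two dimensions agree except for an expected number $O(\eps^6J)$ of indices. The same holds for $W_T'$, with the order reversed.

Divide the indices $u$ into consecutive blocks of length $D$, and the indices $T$ into blocks of length $2D$. By the last paragraph we can assign to each block a random subspace from a fixed $L^{-20K}$-net so that all but an expected number $O(\eps^6J)$ of indices are clean and have their space within $2L^{-20K}$ of that of their block. Let $\mathsf T$ be the list of these subspaces. Then $H(\mathsf T)=O(KJ/D)$.

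Conditioning on $\mathsf T$ changes little. For each $l$ the chain rule gives $\sum_uI(\theta_{u+l};\mathsf T\mid z,\theta_u)\le lH(\mathsf T)$, where $\theta_j=\theta_J$ for $j>J$. Take $l=30K$ and apply Pinsker's inequality. It follows that conditioning changes $\Sigma_u$ by more than $L^{-20K}$ for an expected number $O(\eps^6J)$ of indices only. The same is true of $\Sigma_T'$. The Markov property also gives $\sum_uI(\bi_{u+1};\mathsf T\mid C_{u+1})\le H(\mathsf T)$. Hence $\mathcal F$ exceeds the mean of its values for the conditioned laws by at most $2H(\mathsf T)$. Here the functions $W_u$ are kept as they were.

We now fix a value of $\mathsf T$ and use only the conditioned law. Call a time block \emph{active} if its subspace is $\R$. Call an index \emph{regular} if the following holds with probability at least $1-\eps$.
\begin{itemize}
\item For $u$ in a block with subspace $W$: $\Sigma_u\ge\beta/2$ on $W$, $\operatorname{tr}\Pi_W^\perp\Sigma_u\lesssim L^{-20K}$, and $W_u$ is within $L^{-1}$ of $W$.
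\item For $T$: $\Sigma_T'\ge\beta/2$ if its block is active, and $\Sigma_T'\le L^{-2}$ otherwise.
\end{itemize}
Outside a set of values of $\mathsf T$ of probability $O(\eps)$, at most $\eps^4J$ indices are irregular. Since always $\mathcal F\le O(J)$, it suffices to bound $\mathcal F$ for these values. We discard the incomplete blocks and those with more than $\eps^3D$ irregular indices, by replacing their subspace with $0$. Their total length is $O(\eps J)$.

\subsubsection*{The saturation lemma}
For subspaces $V,W\subset\R^{n-1}$ let $\sigma_i$ be the singular values of $\Pi_V^\perp|_W$, and put
\[
\delta(W|V)=\sum_i\big(1+K^{-1}\log\sigma_i\big)_+ .
\]
This is the dimension of $W$ modulo $V$ at resolution $L^{-K}$: the set $\Pi_V^\perp(W\cap B(0,L^K))$ meets $\sim L^{K\delta(W|V)}$ unit cubes. Using principal angles for the first statement below and covering numbers for the second,
\begin{equation}\label{delta}
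\begin{gathered}
\dim V+\delta(W|V)=\dim W+\delta(V|W)\le n-1,\\
\delta(W|V)\le\delta(W|V')+\delta(V'|V)+1 .
\end{gathered}
\end{equation}
Abbreviate $(x_{v_u},y_{v_u})$ to $(x_u,y_u)$, and let
\[
\cP_u(a,b,T)=(\theta_u,[x_u]_a,[y_u]_b,[t]_T).
\]
For a pair $(u,T)$ with $T\ge2u$ put $b=T-u$, $a=T-2u$, and
\[
u^*=\min\{J,\,M(\lfloor u/M\rfloor+2)\},\qquad a^\circ=\max\{b-u^*+3M,\,\lceil\sqrt J\rceil\}.
\]

\begin{lemma}\label{sat}
Let $u$ range over a block with subspace $W\ne0$, and $T\ge2u$ over an active block.

\textup{(i)} For all but $O(\eps^3D^2/K)$ of the pairs with $b\in K\Z$, and for every subspace $V$,
\begin{align*}
H\big([\Pi_V^\perp y_u]_b\mid\cP_u(a^\circ,b+K,T)\big)&\ge K\delta(W|V)-O(\eps K),\\
H\big([y_u]_b\mid\cP_u(a^\circ,b+K,T),[\Pi_V^\perp y_u]_b\big)&\ge K(\dim W-\delta(W|V))-O(\eps K).
\end{align*}

\textup{(ii)} For all but $O(\eps^3D^2/K)$ of the pairs with $a\in K\Z$ and $a\ge\sqrt J$,
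\[
H\big([x_u]_a\mid\cP_u(a+K,b,T)\big)\ge K-O(\eps K).
\]
\end{lemma}

\begin{proof}
We may assume that $u$ and $T$ are regular. Let $K'=10K$. For (i) put
\begin{gather*}
F=\cP_u(a^\circ,b+K',T),\qquad\widehat F=\cP_u(a^\circ,b-K',T-K'),\\
F^*=\cP_{u^*}(a^\circ+K',b+2K',T),\\
X=([x_{u^*}]_{a^\circ-K'},[y_{u^*}]_{b-K'}),\qquad Y=Z=[t]_{T-K'}.
\end{gather*}
For (ii) put
\begin{gather*}
F=\cP_u(a+3K',b+K',T),\qquad\widehat F=\cP_u(a-K',b-K',T-K'),\\
F^*=\cP_{u^*}(a+4K',b+2K',T),\qquad X=[x_{u^*}]_{a-K'},\\
Y=([y_{u^*}]_{b-2K'},[t]_{T-2K'}),\qquad Z=([y_u]_{b-K'},[t]_{T-K'}).
\end{gather*}

\emph{Step 1: independence.} Apart from the permitted number of pairs,
\begin{equation}\label{indep}
I(\theta_{u^*};\widehat F\mid F)\le L^{-K'},\qquad I(X;Y\mid F^*)\le L^{-K'}.
\end{equation}
For the first bound fix $u$. The partitions $F$ are nested as $T$ varies, and $\widehat F$ is determined by the $F$ belonging to $T-4K'$. So the sum over $T$ telescopes and is $O(KM)$. This suffices since $D\gg M$. For the second bound fix $u^*$, and fix $b$ in case (i) or $a$ in case (ii). Then $X$ does not depend on $u$, and has entropy $O(K)$ given any $F^*$. The partitions $F^*$ are nested, and $(F^*,Y)$ is determined by the $F^*$ belonging to $u-4K'$. So the sum over $u$ is $O(K^2)$, which suffices since $M\gg K$.

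Next we replace $F^*$ by $(F,\theta_{u^*})$. Say that one variable \emph{nearly determines} another if the conditional entropy of the second is at most $L^{-9K}$. We may assume that:
\begin{itemize}
\item $(F,\theta_{u^*})$ nearly determines $F^*$, and $(\ell,[t]_T)$ nearly determines $F$;
\item in case (i), $(F^*,X)$ nearly determines $F$;
\item in case (ii), $(F^*,X)$ nearly determines $[x_u]_{a+3K'}$, and $(F^*,Y)$ nearly determines $Z$.
\end{itemize}
Indeed, by $|v_{u^*}-v_u|\lesssim L^{-u}$ and \eqref{rough}, in each instance the given variable confines the relevant coordinates to intervals $O(L^{-K'})$ times as long as the grid spacing. After a random translation of the grids in $(x,y)$, the conditional entropy has mean $O(L^{-K'})$. So one translation works for all but a proportion $O(L^{-K})$ of the pairs. Translating the grids changes the entropies in the lemma by $O(1)$ only. The chain rule and \eqref{indep} now give
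\begin{equation}\label{indep2}
I(X;Z\mid F,\theta_{u^*})\lesssim L^{-9K}.
\end{equation}

\emph{Step 2: almost periods.} On an atom of $F$ let $(\mathbf x,\mathbf y,\mathbf t)$ be $(L^{-a}x_u,L^{-b}y_u,L^{-T}t)$, measured from a corner, and let $\omega=L^u(v_{u^*}-v_u)$. Set
\[
\begin{array}{llll}
\zeta=\mathbf y,&\eta=\mathbf t,&\phi(\omega,\eta)=\mathbf t\,\omega&\text{in case (i)},\\[2pt]
\zeta=\mathbf x,&\eta=(\mathbf y,\mathbf t),&\phi(\omega,\eta)=\omega\cdot\mathbf y-|\omega|^2\mathbf t/2&\text{in case (ii)}.
\end{array}
\]
Given $F$ and $\omega$, the variable $X$ determines $\zeta-\phi(\omega,\eta)$, and $Z$ determines $\eta$, up to $O(L^{-K'})$. Let $\bar\zeta$ be $\zeta$ plus an independent uniform point of the unit cube. Let $f_\eta$ be the density of $\bar\zeta$ given $(F,Z)$, and $g_\omega$ the density of $\bar\zeta-\phi(\omega,\eta)$ given $(F,\omega)$. By \eqref{indep}, \eqref{indep2} and Pinsker's inequality,
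\begin{equation}\label{tv}
\E\|f_\eta(\cdot+\phi(\omega,\eta))-g_\omega\|_1\lesssim L^{-4K}.
\end{equation}
By \eqref{indep}, this remains true if $\omega$ is resampled independently given $F$.

Let $z'$ be an independent copy of $z$ given $(\ell,[t]_T)$. It has the same $F$ except with probability $O(L^{-8K})$. Independently, given $F$, sample a point $z''$, and then two independent directions $\omega_1,\omega_2$ given $(z'',\theta_u)$. Put
\[
p_i=\phi(\omega,\eta-\eta')-\phi(\omega_i,\eta-\eta'),\qquad i=1,2.
\]
Four applications of \eqref{tv} give $\E\|f_\eta(\cdot+p_i)-f_\eta\|_1\lesssim L^{-4K}$. In case (i) let $W^\circ=W$ and
\[
p=p_2-p_1=(\mathbf t-\mathbf t')(\omega_1-\omega_2).
\]
In case (ii), \eqref{rough} gives $\mathbf y-\mathbf y'=(\mathbf t-\mathbf t')\omega+O(L^{-K'})$. We let $W^\circ=\R$ and
\[
p=p_1+p_2=\tfrac12(\mathbf t-\mathbf t')\big(|\omega-\omega_1|^2+|\omega-\omega_2|^2\big)+O(L^{-K'}).
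\]
In both cases set $p=0$ if the bounds on $\Sigma_u$ in the definition of regularity fail at $z''$. Then $|p|\lesssim1$. With probability $1-O(\eps)$ the law of $p$ given $(\ell,z)$ satisfies
\begin{gather*}
\E(e\cdot p)^2\gtrsim\beta^3\quad\text{for all unit }e\in W^\circ,\\
\E\big(\operatorname{dist}(p,W^\circ)+\|f_\eta(\cdot+p)-f_\eta\|_1\big)\lesssim\eps^{-1}L^{-4K}.
\end{gather*}
We can then choose successively values $p^1,\dots,p^r$ of $p$, with $r=\dim W^\circ$, as follows. Each lies within $L^{-3K}$ of $W^\circ$, changes $f_\eta$ by at most $L^{-3K}$ in $L^1$, and has distance at least $\beta^2$ from the span of the earlier ones.

\emph{Step 3: entropy.} Let $\xi=\sum n_ip^i$, with independent $n_i$ uniform in $\{1,\dots,L^K\}$. Given $(F,Z)$, the laws of $\bar\zeta$ and $\bar\zeta+\xi$ differ by $O(L^{-2K})$ in total variation. The entropies in the lemma concern variables with $L^{O(K)}$ values given the conditioning. So, up to $O(\eps K)$, we may bound them from below by conditioning on $(F,Z)$, replacing $\zeta$ with $\bar\zeta+\xi$, and then conditioning on $\bar\zeta$. This leaves $H([\Pi_V^\perp\xi])$ and $H([\xi])-H([\Pi_V^\perp\xi])$ in case (i), and $H([\xi])$ in case (ii). Now $\xi$ lies within $O(1)$ of $W^\circ\cap B(0,CL^K)$ and gives mass at most $\beta^{-C}L^{-rK}$ to each unit ball. Hence $H([\xi])=rK+O(\eps K)$ and, in case (i), $H([\Pi_V^\perp\xi])=K\delta(W|V)+O(\eps K)$.
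\end{proof}

\section{Summing over scales}\label{sec:count}

The entropies in Lemma \ref{sat} are conditioned on partitions that are not nested, so the chain rule does not add them. We use the following substitute.

\begin{lemma}\label{kernel}
For $i=0,1,\dots$ in a finite range, let $u_i$ be a level and let $\phi_i(z,\ell)\ge0$ vanish almost surely. Let $F_i,X_i$ be functions of $(z,\theta_{u_i})$, with $F_i$ determining $\theta_{u_i}$. Assume that for each value of $F_i$ and each ray $\ell$ with the corresponding cap:
\begin{enumerate}
\item[(a)] $\sum_{i'<i}3^{i-i'}|\phi_{i'}(z,\ell)-\phi_{i'}(z',\ell)|\lesssim1$ whenever $z,z'$ have this value of $F_i$;
\item[(b)] $\sum_ze^{-\phi_i(z,\ell)}\lesssim1$ for every set of such points with distinct values of $X_i$.
\end{enumerate}
Then $I(z;\ell)\ge\sum_i\big(H(X_i\mid F_i)-\eps\big)$.
\end{lemma}

\begin{proof}
For each $z$ define probability measures on rays by letting $P_0^z$ be the law of $\ell$ and
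\[
P_{i+1}^z(\ell)=\frac{e^{-\phi_i(z,\ell)}P_i^z(\ell)}{N_i(z,\theta_{u_i})},\qquad N_i(z,\tau)=\E_{P_i^z}\big(e^{-\phi_i(z,\cdot)}\mid\theta_{u_i}=\tau\big).
\]
Apply Gibbs' inequality to the last of these measures. Since the $\phi_i$ vanish almost surely, it gives $I(z;\ell)\ge-\sum_i\E\log N_i$.

Fix a value of $F_i$, with cap $\tau$, and two points $z,z'$ having that value. Let $o_{i'}$ be the oscillation of $\ln(P_{i'}^z/P_{i'}^{z'})$ over the rays with cap $\tau$. Then
\[
o_{i'+1}\le3o_{i'}+4\sup_\ell|\phi_{i'}(z,\ell)-\phi_{i'}(z',\ell)|.
\]
We understand (a) with this supremum taken in each term. It gives $o_i\lesssim1$, so the measures $P_i^z(\cdot\mid\tau)$ and $P_i^{z'}(\cdot\mid\tau)$ are comparable. By (b), the sum over the values of $X_i$ of the largest corresponding $N_i(z,\tau)$ is $O(1)$. Gibbs' inequality now gives $-\E\log N_i\ge H(X_i\mid F_i)-\eps$.
\end{proof}

\subsubsection*{Patterns and staircases}
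Measure scales in units of $D$. Let $S$ be the interior of the union of the active time blocks, and let $T_*=\sup S$, with $T_*=0$ if $S$ is empty. Put $G=(0,T_*)\setminus S$. For $0\le u<T_*/2$ let $W(u)$ be the subspace of the block containing $u$, and $r(u)=\dim W(u)$. Thus the components of $S$ have even integer endpoints, and $W$ is constant on each interval $[l,l+1)$. We call $(S,W)$ a \emph{pattern}.

\begin{defn}\label{stair}
Let $0\le\rho\le T_*$ be an integer. A \emph{staircase} is a polygonal path from $(\rho,\rho)$ to $(0,0)$ in $\{(a,b):0\le a\le b\}$. It has at most ten segments and its vertices lie in $\frac12\Z^2$. On each segment $a$, or $b$, or both decrease at unit speed. Almost every value of $a$, and of $b$, belongs to a unique point $(a,b)$ of the path.

We say that $a$ is \emph{good} if $a+2u\in S$ for some $u<b-a$ with $r(u)\ge1$. We say that $u$ is \emph{available} at $b$ if $b-a<u<b$ and $b+u\in S$. With $u,u'$ ranging over the available values, put
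\[
c(b)=\begin{cases}
0,&2b\in S,\\
\min\{r(b),\ \min_u\delta(W(b)|W(u))\},&2b\in G,\\
n-1-\max_{u,u'}\big(r(u)+\delta(W(u')|W(u))\big),&2b>T_*,
\end{cases}
\]
an empty maximum being $0$. Finally let $\cD(\rho)$ be the minimum over staircases of
\[
|G\cap(0,2\rho)|+\int_0^\rho c(b)\,db+|\{a\in(0,\rho):a\text{ is not good}\}|,
\]
and let
\[
\Val=|S|-(1-\vt)\max_\rho\big(m\rho-\cD(\rho)\big)-\vt\big(dT_*-\cD(T_*)\big).
\]
\end{defn}

The three terms of $\cD(\rho)$ bound the entropy that $z$ may lack in the variables $t$, $y$ and $x$ inside a ball of radius $L^{D\rho}$.

\begin{proposition}\label{count}
We have $\mathcal F\le D\Val+O(\eps J)$.
\end{proposition}

\begin{proof}
Put $\Omega=D|S|-H(t\mid\ell)+\sum_ue_u$. We claim that
\begin{equation}\label{claim}
H(z\mid[z]_{D\rho})+\Omega\ge D\big(d\rho-\cD(\rho)\big)-O(\eps J).
\end{equation}
The growth condition on $\mu$ and Jensen's inequality give $-\E\log w(z)\ge H(z\mid[z]_{D\rho})-\alpha D\rho-O(1)$. Since
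\[
\mathcal F=D|S|-(1-\vt)\big(\Omega-\E\log w(z)\big)-\vt\big(\Omega+H(z)\big),
\]
the proposition follows from \eqref{claim}.

Fix a staircase and let $t_\circ=\min\{2\rho,T_*\}$. We apply Lemma \ref{kernel} conditionally on $[t]_{Dt_\circ}$, which is determined by each $F_i$ below. We use the functions
\[
\phi^x_a=L^{-a}|x_v(z)-\ell^x(t)|,\qquad\phi^y_{b,V}=L^{-b}|\Pi_V^\perp(y_v(z)-\ell^y(t))|,
\]
where $v$ is the direction of $\ell$ and $t$ is the time of $z$. Suppose that $[t]_T=[t']_T$, that $\ell$ has cap $\theta_u$, and that $(\Delta x,\Delta y,\Delta t)=G_{v_u}(z-z')$. By \eqref{rough}, the changes in these two functions between $z$ and $z'$ are at most a constant times
\begin{equation}\label{var}
L^{-a}\big(|\Delta x|+L^{-u}|\Delta y|+L^{T-2u}+JL\big),\qquad
L^{-b}\big(|\Pi_V^\perp\Delta y|+L^{T-u}+L^{\lceil T/2\rceil}\big).
\end{equation}

The first step has $u_0=0$, $F_0=[t]_{D\rho}$, $X_0=([x]_{b_0},[y]_{b_0})$ and $\phi_0=\phi^x_{b_0}+\phi^y_{b_0,0}$, where $b_0=D\rho+\lceil\eps J\rceil$. Then we follow the staircase, dilated by $D$, through windows $[a,a+K]$ and $[b,b+K]$ with $a,b\in K\Z$. We omit the windows within $\eps J$ of a coordinate of a vertex. In the others we take the following steps.

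\emph{A window of good $a$.} Use $\phi^x_a$, with a level $u$ as in Definition \ref{stair} and the variables of Lemma \ref{sat}(ii). The gain is $K-O(\eps K)$.

\emph{A window of $b$ with $2b<DT_*$.} Let $V$ be the subspace of its block. For $u=b+K-1,\dots,b$ use level $u$, the function $\phi^y_{u,V}$, and $F_i=C_{u+1}$, $X_i=[\Pi_V^\perp y_u]_u$. If $u$ is regular and its block was not discarded, the gain is at least $\codim V-e_u-O(\eps)$. Then use $\phi^y_{b,0}$ with the second inequality of Lemma \ref{sat}(i). Here the level is taken in the block of $b$ itself if $2b/D\in S$, and is otherwise a best available one, if there is any. By \eqref{delta} the total gain is $K(n-1-c(b/D))-\sum e_u-O(\eps K)$, the sum being over the window.

\emph{A window of $b$ with $2b>DT_*$.} Take a best available pair $u,u'$ and let $V$ be the subspace of $u$. Use $\phi^y_{b,V}$ at level $u'$ with the first inequality of Lemma \ref{sat}(i), and then $\phi^y_{b,0}$ at level $u$ with the second. The gain is $K(n-1-c(b/D))-O(\eps K)$.

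The blocks used can be kept fixed while $a$ or $b$ runs through an interval of length $D/2$. For all but a proportion $O(\eps)$ of the windows, the permitted levels in the chosen block fill an interval of length at least $3\eps D$. After omitting a further proportion $O(\eps)$, we can therefore choose each level so that Lemma \ref{sat} applies and the level is at least $\eps D$ from the ends of that interval. In the steps based on Lemma \ref{sat} we also refine the conditioning on $[x_u]_{a+K}$ or $[y_u]_{b+K}$ by $\lceil\eps K\rceil$ digits, at a cost of $O(\eps K)$.

Condition (b) is clear for the first step. In the other steps it holds because, as in \eqref{var}, $\phi_i$ is within $O(1)$ of the distance from $X_i$ to a point depending only on $F_i$ and $\ell$. For (a), note that there are $O(J)$ steps in all, and $O(1)$ per unit of scale. We use \eqref{var} in three situations.
\begin{itemize}
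\item The function $\phi_0$ and the functions from earlier segments vary by $O(L^{-\eps J/2})$. This follows from the omitted windows and the inequalities between $u$ and $b-a$ in Definition \ref{stair}. If the current level lies in the block of $b$, the same bound holds for all earlier $\phi^x_{a'}$, since $a'\ge\eps J$.
\item A function of the same kind ($\phi^x$ or $\phi^y$) from the current segment, at a scale larger by $l$, varies by $O(L^{-\eps(l-1)})$.
\item Any remaining function of the other kind lies on the current, diagonal, segment. If it was used $l$ scales earlier, it varies by $O(L^{-l})$, because the level differs from $b-a$ by at least $\eps D-K\gg M$ in the appropriate direction.
\end{itemize}
As $L^\eps$ is large, (a) follows.

Now $H(z\mid[t]_{Dt_\circ})=H(t\mid\ell,[t]_{Dt_\circ})+I(z;\ell\mid[t]_{Dt_\circ})$. Conditioning further on $[z]_{D\rho}$ costs at most $D(t_\circ-\rho)+H(X_0\mid F_0)+O(\eps J)$. Hence
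\begin{align*}
H(z\mid[z]_{D\rho})\ge{}&H(t\mid\ell,[t]_{Dt_\circ})-\sum_{u<Dt_\circ/2}e_u-D(t_\circ-\rho)\\
&+D\int_0^\rho(n-1-c(b))\,db+D|\{a\text{ good}\}|-O(\eps J).
\end{align*}
At a regular $T$ in an inactive, undiscarded block, $H([t]_{T-1}\mid\ell,[t]_T)=O(\eps)$. Also $e_u\ge-O(\eps)$. So the first two terms on the right add up to at least $D|S\cap(0,t_\circ)|-\Omega-O(\eps J)$. This proves \eqref{claim}.
\end{proof}

\section{Proof of Theorem \ref{cone}: Optimization}\label{sec:opt}

It remains to prove a statement about patterns.

\begin{proposition}\label{opt}
Let $1\le m\le cn$ and $0\le\vt\le2/d$. Then every pattern satisfies $\Val\le\kappa T_*+n$.
\end{proposition}

In this section constants are absolute, and $o(1)$ denotes a quantity that tends to $0$ with the constant $c$ of Theorem \ref{wave}.

\subsubsection*{Removing the Knapp part}
Let $u_\circ$ be the right endpoint of the first unit interval on which $r\ge1$, or $T_*/2$ if there is none. Consider the pattern
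\[
T'=T_*-2u_\circ,\qquad S'=(S-2u_\circ)\cap(0,T'),\qquad W'(u)=W(u+u_\circ).
\]
Define $\cD'$ and $\Val'$ for it with the additional rule that \emph{every $a\in S'$ is good}. The map $(a,b)\mapsto(a,b+u_\circ)$ sends a staircase for the new pattern to part of one for the old. The additional rule is then justified by levels just below $u_\circ$. With $N_\circ=|G\cap(0,2u_\circ)|$ we get
\[
\cD(\rho+u_\circ)\le\cD'(\rho)+N_\circ+u_\circ+n,\qquad\cD(T_*)\le\cD'(T')+N_\circ+du_\circ+n .
\]
Therefore $\Val\le2u_\circ\kappa_1+\Val'+n$. It suffices to prove $\Val'\le T'\max_{k\ge3}\kappa_k$, and we may assume $T'>0$.

We drop the primes and rescale so that $T'=1$. All scales $\rho$ and all vertices used below are, before this rescaling, integers and half-integers respectively. Put
\begin{gather*}
N=|G|,\qquad N_1=|G\cap(\tfrac12,1)|,\qquad\Gamma=\{u:2u\in G\},\qquad k(u)=r(u)+2,\\
g=\max_\rho\,(m\rho-\cD(\rho))\ge0,\qquad h=d-\cD(1).
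\end{gather*}
What we must show is
\begin{equation}\label{goal}
\mathcal L:=N+(1-\vt)g+\vt\Big(h-\frac\alpha2\Big)\ \ge\ \Lambda:=\min_{3\le k\le\lceil\alpha\rceil}\Big(\nu_k+\frac\vt2\min\{k,\alpha\}\Big).
\end{equation}

\subsubsection*{First bounds}
Let $k_0=\min\{\sqrt{2m/\vt},d\}$ and $\nu=m/k_0$. Then $k_0\ge\sqrt{md}$, so $1/k_0\le\nu=o(1)$. Write $\vt k_0/2=\varsigma\nu$. Here $0\le\varsigma\le1$, and $\varsigma=1$ if $k_0<d$. Taking $k=\lfloor\min\{k_0,\alpha\}\rfloor$ shows that
\begin{equation}\label{Lambda}
\Lambda\le(1+\varsigma+o(1))\nu .
\end{equation}

For $\rho\le\frac12$, the diagonal staircase $a=b$ and the additional rule give
\begin{equation}\label{low}
\cD(\rho)\le\int_{\Gamma\cap(0,\rho)}(c(b)+4)\,db\le\int_{\Gamma\cap(0,\rho)}(k(b)+2)\,db .
\end{equation}
For $0<u<\frac12$ let $\pi(u)=d-c(1-u)$, computed on the diagonal. Following the diagonal down to $\frac12$, we find
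\begin{equation}\label{up}
\cD(1-\sigma)\le\cD(\tfrac12)+N_1+\int_\sigma^{1/2}(d-\pi(u))\,du,\qquad0\le\sigma\le\tfrac12 .
\end{equation}
Since $S$ contains an interval ending at $1$, we have $\pi\ge k$ almost everywhere. Hence $h\ge\frac d2-\frac32$ and $\mathcal L\ge N+g/2-\vt$. By \eqref{Lambda} we may assume
\begin{equation}\label{small}
N\le3\nu,\qquad g\le6\nu .
\end{equation}

\subsubsection*{The effective dimension}
Fix $\eta=10^{-2}$, $\eta_1=\eta^3$, $\eta_2=10^{-3}\eta_1$ and $\eta_3=\eta_1\eta_2/2$. Let $u_-$ be the first $u$ with $k(u)\ge(1-2\eta)k_0$, and let $W_0=W(u_-)$. Let $u_+$ be the first $u\ge u_-$ with
\[
k(u_-)+\delta(W(u)|W_0)\ge(1+2\eta)k_0 .
\]
Either is set equal to $\frac12$ if it does not exist. By \eqref{delta}, $k<(1+2\eta)k_0$ on $[0,u_+)$. Let $\hat k(u)=\max_{u'\le u}k(u')$ for $u<u_+$. For $u\ge u_+$ let $\hat k(u)$ be the larger of this maximum and $(1+2\eta)k_0$. Note that $\hat k\le d$. Put $k_1=\lceil\alpha\rceil$. We define a scale $\sigma$ and functions $\bar k\le\hat k$ and $\bar m$ on $[0,\frac12)$, in two cases.

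\emph{Case A: $k_1\ge(1+\eta)k_0$.} Let $\bar k=\min\{\hat k,3k_0\}$. Let $\sigma$ be the first point where $\bar k=3k_0$, or $\frac12$ if there is none. Let $\bar m=m$ before $\sigma$ and $\bar m=0$ after it.

\emph{Case B: $k_1<(1+\eta)k_0$.} Then $d<(1+2\eta)k_0$, so $u_+=\frac12$. Let $\sigma$ be the largest $u\in[0,\frac12]$ for which no $u'>0$ satisfies both $k(u')\ge k_1$ and $1-u+u'\in S$. Before $\sigma$ let $\bar k=\min\{\hat k,k_1-1\}$ and $\bar m=m$. After $\sigma$ let $\bar k=k_1$ and $\bar m=m+k_1-\alpha$. By the choice of $\sigma$,
\begin{equation}\label{caseB}
\pi\ge k_1\ \text{ on }(\sigma,\tfrac12),\qquad|\{u<\sigma:k(u)\ge k_1\}|\le N_1 .
\end{equation}

In both cases $\bar k$ is nondecreasing and
\begin{equation}\label{LW}
\int_0^{1/2}(\bar k-\pi)_+\,du\le9k_0N_1 .
\end{equation}
To see this, fix $\lambda\le3k_0$. If $u'$ is the first point with $k(u')\ge\lambda$, then $\pi(u)\ge\lambda$ whenever $1-u+u'\in S$. This excludes a set of $u>u'$ of measure at most $N_1$. In the same way, using both $u_-$ and $u_+$, we have $\pi(u)\ge(1+2\eta)k_0$ for $u>u_+$ outside a set of measure $2N_1$. So $|\{\pi<\lambda\le\bar k\}|\le3N_1$, and we integrate in $\lambda$.

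Dimensions far from $k_0$ are not optimal, so we can afford to increase them slightly. Put
\[
\tilde k=\begin{cases}
\min\{\bar k+\eta_1k_0,(1-\eta)k_0\},&\bar k<(1-\eta)k_0,\\
\bar k,&(1-\eta)k_0\le\bar k<(1+\eta)k_0,\\
\bar k+\eta_1k_0,&\bar k\ge(1+\eta)k_0 .
\end{cases}
\]
This function is nondecreasing, is constant after $\sigma$, and lies between $\eta_1k_0$ and $4k_0$. We claim that everywhere
\begin{equation}\label{pointwise}
\frac{2\bar m}{\tilde k}+\vt(\bar k+m-\bar m)\ge2\Lambda .
\end{equation}
In the middle range $\bar k$ is an integer at most $k_1$, and the left side is twice one of the terms defining $\Lambda$. If $\bar m=0$, then $k_0<d$ and the left side is at least $6\nu$. Otherwise $\bar m=m$ and $x=\bar k/k_0$ satisfies $|x-1|\ge\eta$, with $\varsigma=1$ if $x>1$. Then
\[
\frac1{x+\eta_1}+\varsigma x-(1+\varsigma)\ge\frac1{x+\eta_1}+x-2\ge\frac{\eta^2}2,
\]
and \eqref{pointwise} follows from \eqref{Lambda}.

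Finally put
\[
\cK(\rho)=\int_{\Gamma\cap(0,\rho)}\tilde k,\qquad\cX(\rho)=\int_0^\rho(k-\bar k)_+,\qquad\cM(\rho)=\int_0^\rho\bar m .
\]
In Case A we have $\cX(\sigma)=0$. In Case B, \eqref{caseB} gives $\cX(\sigma)\le(m+1)N_1=o(k_0N_1)$.

\subsubsection*{Structure of efficient patterns}
The next lemma removes the loss in \eqref{low}. It also gives a gain from the upper part of $\Gamma$, which will pay for the error in \eqref{LW}. We use Ruzsa's theorem \cite{Ru}: a bounded open set $E\subset\R$ satisfies
\begin{equation}\label{ruzsa}
|E+E|\ge\min\{3|E|,\ |E|+\operatorname{diam}E\}.
\end{equation}

\begin{lemma}\label{front}
Let $0<\rho\le\frac12$ and $\gamma=|\Gamma\cap(0,\rho)|$. If $\eta_1k_0\gamma\le m\rho$ and $g\le m\rho/400$, then
\[
\cD(\rho)\le\cK(\rho)+\cX(\rho)-\eta_3k_0|\Gamma\cap(\rho/4,\rho)| .
\]
\end{lemma}

\begin{proof}
In this proof we intersect $\Gamma$ with $(0,\rho)$ and $G$ with $(0,2\rho)$, so $|G|=2\gamma$. For any staircase and $b\in\Gamma$ we have $c(b)+2\le\tilde k+(k-\bar k)_+$. Call $b$ \emph{cheap} if this holds with $\eta_1k_0$ subtracted from the right side. Let
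\begin{gather*}
E_0=\{u\in\Gamma\cap(u_-,u_+):k(u)\ge(1-4\eta)k_0\},\\
E=\{b\in E_0:b+u\notin S\text{ for all }u\in E_0\text{ with }u<b\}.
\end{gather*}
After removing finitely many points, both are unions of open blocks, and $E+E\subset G$. By the definition of $\tilde k$, every point of $\Gamma\setminus E_0$ is cheap. For $b,u\in E_0$, \eqref{delta} gives
\[
\delta(W(b)|W(u))\le\delta(W(b)|W_0)+\delta(W_0|W(u))+1\le4\eta k_0+6\eta k_0+1 .
\]
So $b\in E_0$ is cheap whenever some $u\in E_0$ is available at $b$.

Suppose first that $|\Gamma\setminus E|\ge\eta_2\gamma$. On the diagonal staircase all of $\Gamma\setminus E$ is cheap. By \eqref{low}, $\cD(\rho)\le\cK(\rho)+\cX(\rho)-(\eta_1\eta_2k_0-2)\gamma$, which is enough.

Now suppose that $|\Gamma\setminus E|<\eta_2\gamma$. By \eqref{ruzsa}, $\operatorname{diam}E\le(1+\eta_2)\gamma$. So $E$ misses at most $2\eta_2\gamma$ of its convex hull, and $E+E$ contains an interval of length $(2-10\eta_2)\gamma$. Let $t_1<t_2$ be the endpoints of the component of $G$ containing it. Then
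\begin{equation}\label{remote}
|G\setminus[t_1,t_2]|\le10\eta_2\gamma .
\end{equation}
To locate this component, let $\rho_0=\inf E$. By \eqref{low},
\[
m\rho_0-g\le\cD(\rho_0)\le2k_0\eta_2\gamma\le m\rho/500,
\]
so $\rho_0\le\rho/200$. Since $\gamma=o(\rho)$, both $\sup E$ and $t_2$ are less than $\rho/50$.

Let $w$ be a median of $E$, and choose $b_0\in[\rho/6,\rho/4]$. Use the staircase with vertices
\[
(\rho,\rho),\quad(\rho-w,\rho),\quad(b_0-w,b_0),\quad(0,b_0),\quad(0,0).
\]
By \eqref{remote}, every subset of $(t_2,2\rho)$ of measure at least $\gamma/3$ meets $S$. Apply this to $b+(E\cap(w,\rho))$. It shows that all of $\Gamma\cap(\rho/4,\rho)$ is cheap. Next we check which $a$ are good.
\begin{itemize}
\item If $\rho-w<a<\rho$, then $a$ is good unless $a\in G$.
\item If $t_2<a<\rho-w$, then $a$ is good, because $a+2(E\cap(0,w))$ meets $S$.
\item If $t_2-t_1<a<t_2$, then $b-a>\rho/50$. Here $a$ is good, because $a+(2E\cap[t_1,t_2])$ meets $S$.
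\item If $a<t_2-t_1$, then again $b-a>\rho/50$, and $u=(t_2-a)/2$ lies in $\Gamma$. Since $S$ contains an interval starting at $t_2$, the scale $a$ is good unless $r(u)=0$.
\end{itemize}
Let $\Gamma^\flat=\{u\in\Gamma:u>\rho/4\text{ or }r(u)=0\}$. All of $\Gamma^\flat$ is cheap, and the scales that are not good have measure at most $4|\Gamma^\flat|$. Hence $\cD(\rho)\le\cK(\rho)+\cX(\rho)-(\eta_1k_0-4)|\Gamma^\flat|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{opt}]
We first claim that
\begin{equation}\label{supply}
\cK(\rho)\ge\cM(\rho)-400g-o(k_0N_1),\qquad\rho\le\sigma .
\end{equation}
If the hypotheses of Lemma \ref{front} hold, this follows from $m\rho-g\le\cD(\rho)$ and the bound on $\cX(\sigma)$. If the first fails, use $\cK(\rho)\ge\eta_1k_0\gamma$. If the second fails, \eqref{supply} is trivial.

By \eqref{small}, Lemma \ref{front} applies to every $\rho\ge\frac14$. Since $|\Gamma\cap(\frac14,\frac12)|=N_1/2$, we obtain
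\begin{equation}\label{half}
\cD(\tfrac12)\le\cK(\tfrac12)+\cX(\tfrac12)-\tfrac12\eta_3k_0N_1 .
\end{equation}
Our second claim is
\begin{equation}\label{surplus}
\cK(\tfrac12)\ge\cM(\tfrac12)+\tfrac14\eta_3k_0N_1-400g .
\end{equation}
In Case A we have $\cM(\frac12)=m\sigma$ and $\cK(\frac12)-\cK(\sigma)\ge3k_0|\Gamma\cap(\sigma,\frac12)|$. If $\sigma\le\frac14$, combine this with \eqref{supply}, which has no error term in this case. If $\sigma>\frac14$, combine it with Lemma \ref{front} at $\rho=\sigma$. In Case B we have $\pi\ge k_1+(k-\bar k)_+$ after $\sigma$. So \eqref{up} and \eqref{half} give
\[
m(1-\sigma)-g\le\cK(\tfrac12)+\cX(\sigma)+N_1-\tfrac12\eta_3k_0N_1+(d-k_1)(\tfrac12-\sigma).
\]
This implies \eqref{surplus}, because $m(1-\sigma)-(d-k_1)(\frac12-\sigma)=\cM(\frac12)$.

Next, $\pi\ge\bar k+(k-\bar k)_+-(\bar k-\pi)_+$. Thus \eqref{up} with $\sigma$ replaced by $0$, together with \eqref{LW} and \eqref{half}, gives
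\[
h\ge\frac d2-\cK(\tfrac12)+\int_0^{1/2}\bar k\,du-10k_0N_1 .
\]
Let $\lambda=2/\tilde k-\vt$. It is nonincreasing, is constant after $\sigma$, and lies between $1/(4k_0)$ and $2/(\eta_1k_0)$. Since $N=\int(2/\tilde k)\,d\cK$ and $\vt k_0=o(1)$,
\[
\mathcal L\ge\int_0^{1/2}\lambda\,d\cK+\vt\int_0^{1/2}(m+\bar k)\,du+\frac g2-o(N_1).
\]
Summation by parts, with \eqref{supply} at the jumps of $\lambda$ and \eqref{surplus} at $\frac12$, gives
\[
\int_0^{1/2}\lambda\,d\cK\ge\int_0^{1/2}\lambda\bar m\,du+\frac{\eta_3}{16}N_1-o(N_1)-o(g).
\]
If the constant $c$ of Theorem \ref{wave} is small enough, the error terms are absorbed. Then \eqref{pointwise} yields
\[
\mathcal L\ge\int_0^{1/2}\Big(\frac{2\bar m}{\tilde k}+\vt(\bar k+m-\bar m)\Big)du\ge\Lambda,
\]
which is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
Let $\vt\le2/d$. Since $DT_*\le2J$ and $\kappa\ge0$, Propositions \ref{count} and \ref{opt} give $2\log\mathcal A\le2\kappa J+O_n(\eps J)$ for large $J$, uniformly over admissible families. Lemma \ref{factor} then proves the theorem. At $\vt=2/d$ we have $\kappa=0$, so the remaining values of $q$ follow by interpolation with $\|Ef\|_\infty\lesssim\|f\|_2$.
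\end{proof}

\begin{proof}[Proof of Theorem \ref{wave}]
Decompose $u$ into half waves, dyadic frequency annuli and boundedly many sectors. The low frequencies are bounded on the unit ball. For the part at frequency $R$, dilate by $R$ and multiply the dilated measure by $R^\alpha/\langle\mu\rangle_\alpha$. Theorem \ref{cone} bounds its $L^q(d\mu)$ norm by $\langle\mu\rangle_\alpha^{1/q}R^{\frac n2-\frac\alpha q+\frac\kappa2+\eps}$ times the $L^2$ norm of the half wave data. Summing over $R$ gives the upper bound.

The lower bounds corresponding to $0$ and $\kappa_1$ are in \cite[Section 4]{CHL}. If $\kappa=\kappa_k>0$ with $k\ge3$, then $\vt<2/d$ and $\nu_k\le\Lambda=o(1)$ by \eqref{Lambda}. So Proposition \ref{nec} applies.
\end{proof}

\section{Proof of Proposition \ref{nec}}\label{sec:nec}

Let $Q=R^{\nu_k/2}$, so that $Q^2\le R^{1/2}$, and let $c_1$ be a small constant. Split $v=(v',v'')$ and $y=(y',y'')$ in $\R^{k-2}\times\R^{d-k}$. Let $f$ be the indicator function of the set $\Omega$ of those $(\lambda,v)$ in the domain of $E$ with
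\[
\lambda\le1+c_1R^{-1},\qquad\operatorname{dist}(v',Q^{-1}\Z^{k-2})\le c_1R^{-1},\qquad|v''|\le c_1R^{-1/2}.
\]
Let $X$ be the set of $z\in[0,R)^d$ with
\[
\operatorname{dist}(y',Q\Z^{k-2})\le c_1,\qquad|y''|\le R^{1/2},\qquad\operatorname{dist}(t,2Q^2\Z)\le c_1 .
\]
For $z\in X$ and $(\lambda,v)\in\Omega$, the number $\lambda(x-v\cdot y+|v|^2t/2)$ is within $O(c_1)$ of $x+\Z$. Hence $|Ef|\sim|\Omega|$ on $X$. Moreover
\[
|\Omega|\sim R^{-1}(Q/R)^{k-2}R^{-\frac{d-k}2},\qquad|X|\sim R^{\frac{d+k}2}Q^{-k}=R^{\frac{\alpha+\min\{k,\alpha\}}2}.
\]
It follows that
\[
\frac{\|Ef\|_{L^q(X)}^2}{\|f\|_2^2}\sim|\Omega||X|^{1-\vt}\sim RQ^{-2}|X|^{-\vt}\sim R^{\kappa_k}.
\]

It remains to check the growth condition. Up to a bounded error, $\log\sup_z|X\cap B(z,r)|$ is a piecewise linear function of $\log r$. Its slopes on $[1,Q]$, $[Q,Q^2]$, $[Q^2,R^{1/2}]$ and $[R^{1/2},R]$ are $d-k+1$, $d-1$, $d$ and $k$. It is convex up to $r=R^{1/2}$, so only $r=R^{1/2}$ and $r=R$ need to be tested. At these radii the measure is comparable to $R^{(d-k\nu_k)/2}\le R^{\alpha/2}$ and to $|X|\lesssim R^\alpha$. Thus $|X\cap B(z,r)|\lesssim r^\alpha$ for all $r>0$. Rescaling to the unit ball and letting $R\to\infty$, we see that \eqref{fs} forces $s\ge\frac n2-\frac\alpha q+\frac{\kappa_k}2$. \qed

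\begin{thebibliography}{99}
\bibitem{BBCRV} J. A. Barcel\'o, J. Bennett, A. Carbery, A. Ruiz and M. C. Vilela, \emph{Some special solutions of the Schr\"odinger equation}, Indiana Univ. Math. J. \textbf{56} (2007).
\bibitem{Bo} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.
\bibitem{CHL} C.-H. Cho, S. Ham and S. Lee, \emph{Fractal Strichartz estimate for the wave equation}, Nonlinear Anal. \textbf{150} (2017), 61--75.
\bibitem{Du} X. Du, \emph{Upper bounds for Fourier decay rates of fractal measures}, J. Lond. Math. Soc. \textbf{102} (2020).
\bibitem{DHL} X. Du, T. L. J. Harris and J. Li, \emph{The divergence set for the wave equation in higher dimensions}, arXiv:2609.19691.
\bibitem{DKWZ} X. Du, J. Kim, H. Wang and R. Zhang, \emph{Lower bounds for estimates of the Schr\"odinger maximal function}, Math. Res. Lett. \textbf{27} (2020).
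\bibitem{Er} M. B. Erdo\u gan, \emph{A note on the Fourier transform of fractal measures}, Math. Res. Lett. \textbf{11} (2004).
\bibitem{Gu} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. \textbf{221} (2018).
\bibitem{Ha1} T. L. J. Harris, \emph{Refined Strichartz inequalities for the wave equation}, arXiv:1805.07146.
\bibitem{Ha2} T. L. J. Harris, \emph{Improved decay of conical averages of the Fourier transform}, Proc. Amer. Math. Soc. \textbf{147} (2019).
\bibitem{Hi} I. I. Hirschman, \emph{A note on entropy}, Amer. J. Math. \textbf{79} (1957).
\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014).
\bibitem{Ob} D. M. Oberlin, \emph{Packing spheres and fractal Strichartz estimates in $\R^d$ for $d\ge3$}, Proc. Amer. Math. Soc. \textbf{134} (2006).
\bibitem{Or} T. Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, arXiv:2410.06872.
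\bibitem{Ru} I. Z. Ruzsa, \emph{Diameter of sets and measure of sumsets}, Monatsh. Math. \textbf{112} (1991), 323--328.
\bibitem{St} R. S. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. \textbf{44} (1977).
\bibitem{Wa} X. Wang, \emph{Cone restriction estimates under half-scale dimensional conditions}, arXiv:2610.16294.
\bibitem{Wo} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. \textbf{10} (2000).
\bibitem{Wu} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.
\bibitem{ZZ} Yingyu Zhao and Yunhao Zhao, \emph{Sharp Fourier decay of fractal measures on the paraboloid in $\R^3$}, arXiv:2612.20943.
\end{thebibliography}

\end{document}
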